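\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bbH}{\mathbb H}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frz}{\mathfrak z}
\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\newcommand{\caF}{\mathcal F}
\newcommand{\caG}{\mathcal G}
\newcommand{\caI}{\mathcal I}
\newcommand{\caO}{\mathcal O}
\newcommand{\caP}{\mathcal P}
\newcommand{\caQ}{\mathcal Q}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\irr}{\mathrm{irr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
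\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The spherical unitary duals of split real and $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a spherical representation of a split real group is unitary whenever the spherical representation of the split $p$-adic group with the same real parameter is unitary. This is the open half of a conjecture of Barbasch and Ciubotaru. The proof transports Hermitian forms along a projection from the space of real Langlands parameters to the space of $p$-adic ones.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we transfer unitarity from the graded affine Hecke algebra to split real groups of every type. Let $G_\R$ be the real points of a split simple adjoint group, with maximal compact subgroup $K_\R$. We reserve the letter $G$ for the complex \emph{dual} group, which is simply connected. Write $\frg$ for its Lie algebra, $W$ for its Weyl group and $\Lambda$ for its coroot lattice, and set $\frh=\Lambda\otimes\R$. Let $\bbH$ be the corresponding graded affine Hecke algebra with equal parameters.

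Each $\lam\in\frh_\C$ determines an irreducible spherical Harish-Chandra module $\irr_\R(\lam)$ and an irreducible spherical $\bbH$-module $\irr_\bbH(\lam)$. For $\lam\in\frh$, the latter is unitary exactly when the spherical representation of the split $p$-adic group with parameter $\lam$ is unitary (\cite{BM1}, \cite{BM2}).

\begin{theorem}\label{t:main}
Let $\lam\in\frh$. If $\irr_\bbH(\lam)$ is unitary, then $\irr_\R(\lam)$ is unitary.
\end{theorem}

Neither property changes under isogeny, and both reduce to real $\lam$ by unitary induction. So the theorem extends at once to split reductive groups and complex $\lam$.

The opposite implication comes from the theory of petite $K$-types (\cite{B1}, \cite{B2}; for type $E$ it is stated in \cite[\S1.4]{BC}, where the details are deferred). We neither use nor reprove it. Together the two implications give the equality of the real and $p$-adic spherical unitary duals conjectured in \cite[\S1.4]{BC}. The tables of \cite{C1} and \cite{BC} then describe the spherical unitary duals of the split real groups of types $F_4$, $E_6$, $E_7$ and $E_8$.

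Theorem \ref{t:main} was known for classical groups \cite{B2}, for $G_2$ \cite{V3}, for irreducible principal series (see \cite{C2}), and for unipotent parameters \cite{Mi}. In the direction we treat, one must deduce positivity on infinitely many $K$-types from positivity on finitely many $W$-types. The functors of Ciubotaru and Trapa (\cite{CT1}, \cite{CT2}) run the other way, and they are built from the standard representation of a classical group. The geometry behind \cite{CT1} is an embedding of the $p$-adic parameter space into the real parameter space of \cite{ABV}. It has been extended under a hypothesis on $\lam$ in \cite{BT}, and a related comparison appears in \cite{DHXZ}. We use a projection in place of an embedding, and the projection exists in all types.

The proof goes as follows. The projection is not proper, so its direct image does not commute with duality. In Section \ref{s:geom} we show that it does commute with duality on an explicit open set of covectors (Theorem \ref{t:geom}). In Section \ref{s:proj} we realize the projective Harish-Chandra modules, with their invariant forms, as sheaves on the real parameter space (Theorem \ref{t:model}). This adapts the method of Bezrukavnikov and Vilonen \cite{BV}, who treat regular integral infinitesimal character and do not consider forms. In Section \ref{s:unit} we conclude that real signatures obey the $p$-adic wall-crossing relations. As a result, the number of negative squares on a given $K$-type is bounded by a \emph{linear} function of the $W$-character of the unitary $\bbH$-module (Theorem \ref{t:linear} and Lemma \ref{l:near}). This step follows the signature arguments of Vogan \cite{V2} and Barbasch--Moy \cite{BM1}. We evaluate the linear function on unitarily induced modules, where it vanishes.

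The $p$-adic classification enters only in Section \ref{ssec:proof}, where it supplies an upper bound on unitary parameters.

\section{Geometric relationship between real and $p$-adic parameters}\label{s:geom}

Until Section \ref{ssec:proof} we assume that $-1\in W$. Sheaves, algebras and modules are taken over $\R$, and complexified when convenient. Set $Z=\R[\frh]^W$. For $\lam\in\frh$, let $\caO_\lam$ be the ring of germs of real analytic functions on $\Spec Z$ at $\lam$. It is a henselian local ring. Write $\frg_i(\lam)$ for the $i$-eigenspace of $\ad(\lam)$ and $L(\lam)$ for the centralizer of $\lam$ in $G$.

\subsection{Forms and specialization.}\label{ssec:forms}
Suppose a connected reductive group $H$ acts on a variety $Y$, and let $\eta$ be a real combination of cocharacters of a maximal torus. Let $D_H(Y)_\eta$ be the category with the objects of the equivariant derived category and with morphisms
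\[
\bigoplus_n\Hom(A,B[2n])\otimes_{H_H^*(\mathrm{pt})}\{\text{analytic germs on $\Spec H_H^*(\mathrm{pt})$ at }\eta\}.
\]
Even shifts are trivial in this category, and we omit them. For $H=L(\lam)$, translation by $\lam$ identifies the germs at $0$ with $\caO_\lam$.

A \emph{form} on $A$ is a symmetric pairing $A\otimes A\to\omega_Y$ which identifies $A$ with its Verdier dual $\mathbb DA$. The semisimple complexes make up a Krull--Schmidt subcategory of $D_H(Y)_0$. By \cite{QSS}, a form on such a complex is an orthogonal sum of pieces, each involving only one indecomposable object and its dual. Suppose $I$ is indecomposable, $\End(I)$ has residue field $\R$, and $b_I$ is a form on $I$. Then the piece involving $I$ is a sum of copies of $(I,b_I)$ and $(I,-b_I)$, and the two multiplicities depend only on the isometry class.

Let $H'$ be the centralizer of $\eta$, and let $i:Y'\to Y$ be its fixed locus. The localization theorem (see \cite{L1}, \cite{EM}) says that restriction $D_H(Y)_\eta\to D_{H'}(Y)_\eta$ is fully faithful, and that
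\[
i_!:D_{H'}(Y')_\eta\longrightarrow D_{H'}(Y)_\eta
\]
is an equivalence with inverse $i^!\simeq i^*$. The inverse is also isomorphic to hyperbolic localization, so it preserves semisimplicity \cite{Br}. All our complexes on $Y'$ descend to the quotient of $H'$ by the torus which $\eta$ generates. For such complexes, translation by $\eta$ identifies morphisms in $D_{H'}(Y')_\eta$ with morphisms in $D_{H'}(Y')_0$. We call the resulting passage from $D_H(Y)_\eta$ to $D_{H'}(Y')_0$ \emph{specialization}. It commutes with duality and with $!$-direct images, because $i_!$ does. A finite diagram in $D_H(Y)_0$ makes sense in $D_H(Y)_\eta$ for all small $\eta$, and so it can be specialized.

\subsection{Geometry of $\bbH$-modules.}\label{ssec:hecke}
We recall results from \cite{L1}, \cite{L2}, \cite{EM} and \cite{BM1}; see also \cite[\S2]{BC}. Let $\Sigma$ be the $G\times\C^\times$-equivariant Springer sheaf on the nilpotent cone of $\frg$. Specialize at $(\lam,1)$, and set the parameter of $\C^\times$ equal to $1$. This gives a semisimple object $\Sigma_\lam$ of $D_{L(\lam)}(\frg_1(\lam))_0$ with
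\[
\End(\Sigma_\lam)=\bbH\otimes_Z\caO_\lam .
\]
Its indecomposable summands correspond to the irreducible $\bbH$-modules with central character $\lam$. We normalize the action so that the skyscraper $\delta_0$ at the origin corresponds to $\irr_\bbH(\lam)$.

The unshifted Fourier--Sato transform of such a summand is an intersection cohomology complex on $\frg_{-1}(\lam)$. It extends a local system $\phi$, placed in even degree, on an orbit $L(\lam)f$. We call $\gam=(\lam,f,\phi)$ a \emph{parameter}, and write $I_\gam$ for the summand and $\irr(\gam)$ for the module. Thus $\gam$ is the usual geometric parameter of the Iwahori--Matsumoto dual of $\irr(\gam)$. The local systems which occur have finite monodromy and are absolutely irreducible over $\R$. Hence $\End(I_\gam)$ has residue field $\R$, and we may fix a form $b_\gam$ on $I_\gam$.

Let $f\in\frg_{-1}(\lam)$. After conjugating by $L(\lam)$, we find a Lie triple $\{e,h,f\}$ with $h\in\frh$ and
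\[
\lam=h/2+\nu,
\]
where $\nu$ lies in the centralizer $\frz$ of the triple. There is a Levi subgroup $M$, centralizing $\nu$, in whose Lie algebra the triple is distinguished. Set
\[
E(f,\nu)=\Ind_{\bbH_M}^{\bbH}\bigl(\irr_{\bbH_M}(h/2)\otimes\C_\nu\bigr).
\]
We need the following facts.
\begin{enumerate}
\item[(H1)] Call $\gam$ \emph{basic} if $\nu=0$; the orbit of $f$ is then open. For basic $\gam$, the module $\irr(\gam)$ is the dual of a tempered module, and is unitary. The $W$-characters of these modules, for $\gam$ taken up to conjugacy, are a basis of the representation ring $R(W)$.
\item[(H2)] If $(h/2+\nu,f,\phi)$ is a parameter, then so is $(h/2+t\nu,f,\phi)$ for every $t>0$.
\item[(H3)] Every constituent of $E(f,\nu)$ is attached to an orbit whose closure contains $f$. If the orbit of $f$ is open, the $W$-character of $\irr_\bbH(\lam)$ is a sum of $W$-characters of constituents of $E(f,0)$.
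\item[(H4)] Take Fourier transforms and restrict to an $L(\lam)$-stable open subset of $\frg_{-1}(\lam)$. Every morphism there between objects $I_\gam$ extends to the whole space. There are no nonzero morphisms there from $\Sigma_\lam$ to an indecomposable semisimple complex other than the $I_\gam$.
\end{enumerate}
The last item is parity vanishing together with the orthogonality of different cuspidal supports.

The Verdier self-duality of $\Sigma$ induces the anti-involution of $\bbH$ which fixes the simple reflections and the polynomial generators. Compose this self-duality with the central element $-1\in W$. We obtain a form on $\Sigma$ whose anti-involution is the usual star operation of $\bbH$. We scale it to be the standard form on $\delta_0$. The induced form on the multiplicity space $\irr(\gam)$ of $I_\gam$ is then invariant. \emph{When $\irr(\gam)$ is unitary, we choose the sign of $b_\gam$ to make this form positive.} For $\delta_0$ we may thus take the standard form.

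\subsection{Moderate parameters and systems of forms.}
Define the open set
\[
U_\lam=\{f\in\frg_{-1}(\lam)\mid \ad(f)\text{ is injective on }\frg_i(\lam)\text{ for all real }i\ge3\},
\]
and call $(\lam,f,\phi)$ \emph{moderate} if $f\in U_\lam$. The eigenvalues of $\ad(\lam)$ on the kernel of $\ad(f)$ have the shape
\begin{equation}\label{e:eig}
\beta(\nu)-j/2 .
\end{equation}
Here $\beta$ is a weight of $\frz$ on the multiplicity space of the $(j+1)$-dimensional representation of the triple in $\frg$. So $f\in U_\lam$ if and only if all the numbers \eqref{e:eig} are less than $3$. This condition persists when $\nu$ is replaced by $t\nu$ with $0\le t\le1$.

Divide the $L(\lam)$-equivariant derived category of $\frg_1(\lam)$ by the complexes whose Fourier transform vanishes on $U_\lam$, and localize at $0$ as in Section \ref{ssec:forms}. Call the result $\caQ_\lam$. It inherits Verdier duality, and the Fourier transform identifies it with $D_{L(\lam)}(U_\lam)_0$. The Fourier transform exchanges restriction to a fixed subspace with direct image under the dual projection, so it commutes with specialization. Thus for $\lam'=\lam+\eta$ near $\lam$, a form in $\caQ_\lam$ has a specialization which is well defined over $U_\lam\cap\frg_{-1}(\lam')\subset U_{\lam'}$.

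A \emph{system} $\Phi$ assigns to each $\lam\in\frh$ an isometry class of forms $\Phi_\lam$ on a semisimple object of $\caQ_\lam$, compatibly with conjugation by $W$. We require that for $\lam'$ near $\lam$, the specialization of $\Phi_\lam$ be isometric to $\Phi_{\lam'}$ over $U_\lam\cap\frg_{-1}(\lam')$. If $\gam$ is moderate and $\Phi_\lam$ contains $a$ copies of $(I_\gam,b_\gam)$ and $n$ copies of $(I_\gam,-b_\gam)$, set
\[
d_\gam(\Phi)=a+n,\qquad s_\gam(\Phi)=a-n,\qquad n_\gam(\Phi)=n .
\]
For example, the isotypic part $\Sigma^\sigma$ of $\Sigma$ for a $W$-type $\sigma$ gives a system. In this case $d_\gam$ and $s_\gam$ are the dimension and the signature of the $\sigma$-isotypic part of $\irr(\gam)$.

\subsection{The projection.}
We use the notation of \cite{CT1} for the real parameter space. Let $G(\lam)$ and $K(\lam)$ be the centralizers of $\exp(2\pi i\lam)$ and $\exp(\pi i\lam)$. Both are connected. The second is the fixed group of the involution $\theta=\Ad\exp(\pi i\lam)$ of the first. Let $P(\lam)$ and $N(\lam)$ be the connected subgroups of $G(\lam)$ given by the eigenvalues $\le0$ and $>0$ of $\ad(\lam)$, and set $X(\lam)=G(\lam)/P(\lam)$. The $K(\lam)$-orbit of the base point is closed. Let $\delta_\lam$ be its constant sheaf, with the form given by the complex orientation.

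Identify $N(\lam)$ with the open cell of $X(\lam)$, and set
\[
S(\lam)=(K(\lam)\cap N(\lam))\backslash N(\lam).
\]
The exponential identifies $S(\lam)$ with $\frg_1(\lam)\oplus\frg_3(\lam)\oplus\cdots$. Let $p:S(\lam)\to\frg_1(\lam)$ be the first projection. It is induced by a homomorphism on $N(\lam)$. A $K(\lam)$-equivariant complex $\caF$ on $X(\lam)$ restricts and descends to an $L(\lam)$-equivariant complex $\caF_S$ on $S(\lam)$. Define
\[
\Pi(\caF)=p_!\caF_S\in\caQ_\lam .
\]
The ring $H^*_{G(\lam)}(X(\lam))=H^*_{L(\lam)}(\mathrm{pt})$ makes $D_{K(\lam)}(X(\lam))_0$ linear over $\caO_\lam$. The functor $\Pi$ is $\caO_\lam$-linear, and $\Pi(\delta_\lam)=\delta_0$.

\begin{theorem}\label{t:geom}
The natural map $p_!\caF_S\to p_*\caF_S$ is an isomorphism in $\caQ_\lam$. Hence $\Pi$ commutes with duality and takes forms to forms. If $\caF$ is semisimple, so is $\Pi(\caF)$.
\end{theorem}

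We first locate the critical points.

\begin{lemma}\label{l:crit}
Let $f\in U_\lam$ and $x\in S(\lam)$. Suppose that $p(x)=0$, and that the differential of $\langle f,p(\cdot)\rangle$ at $x$ lies in the singular support of $\caF_S$. Then $x$ is the origin.
\end{lemma}

\begin{proof}
Represent $x$ by $u=\exp(v)$ with $v=v_1+v_3+\cdots$. Identify the cotangent space of $X(\lam)$ at $uP(\lam)$ with $\Ad(u)$ of the sum of the negative integral eigenspaces. For $y$ in the Lie algebra of $N(\lam)$ we have $\langle\Ad(u)f,y\rangle=\langle f,y\rangle$. So the differential in question is $\Ad(u)f$. By equivariance it is orthogonal to the Lie algebra of $K(\lam)$, which means that $\theta(\Ad(u)f)=-\Ad(u)f$. Since $\theta(f)=-f$, the element $\theta(u)^{-1}u=\exp(2v)$ centralizes $f$. Therefore $[f,v_i]=0$ for all $i$, and $v_i=0$ for $i\ge3$. Finally $v_1=p(x)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:geom}]
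We imitate the proof of \cite[Theorem 3.7.7]{KS}. On $S(\lam)\times U_\lam$ consider the pullback $A$ of $\caF_S$, the function $r(x,f)=\mathrm{Re}\langle f,p(x)\rangle$, and the complex
\[
J=(R\Gamma_{r\ge0}A)_{r\le0}\simeq R\Gamma_{r\ge0}(A_{r\le0}).
\]
Let $q$ be the projection to $U_\lam$ and $o$ the zero section. These complexes are conic for the contracting action of $\exp(\R\lam)$ on the first factor. So $q_!=o^!$ and $q_*=o^*$ on them. As $r$ vanishes on the zero section, we get
\[
q_!J=q_!(A_{r\le0}),\qquad q_*J=q_*R\Gamma_{r\ge0}A .
\]
By base change, the right sides are the Fourier transforms of $p_!\caF_S$ and $p_*\caF_S$ over $U_\lam$. The natural map between them is the natural map $q_!J\to q_*J$.

The support of $J$ consists of points where $dr$ lies in the singular support of $A$. At such a point the derivative in $f$ vanishes, so $p(x)=0$, and Lemma \ref{l:crit} applies. Hence $J$ is supported on the zero section, and $q_!J\to q_*J$ is an isomorphism.

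Now suppose $\caF$ is semisimple. Replace the fiber of $p$ by its projective completion. This factors $p$ equivariantly as $\bar p\circ\iota$, with $\iota$ open and $\bar p$ projective. The map $p_!\caF_S\to p_*\caF_S$ factors through $\bar p_*\iota_{!*}\caF_S$, which is semisimple by the decomposition theorem. So $\Pi(\caF)$ is a retract of a semisimple object of $\caQ_\lam$.
\end{proof}

\begin{example}
Let $G=\mathrm{SL}(2,\C)$, with positive root $\alpha$. If $\alpha(\lam)=1$, then $p$ is an isomorphism. If $\alpha(\lam)=3,5,\dots$, then $p$ collapses a line and $U_\lam$ is empty. These are the reducibility points of the real spherical principal series which have no $p$-adic counterpart.
\end{example}

\section{Images of projective modules}\label{s:proj}

\subsection{The forms $B_F$.}
Let $\mathcal U$ be the enveloping algebra of $G_\R$, with center $Z$, and let $\mathfrak k$ be the Lie algebra of $K_\R$. For a finite-dimensional algebraic representation $F$ of $G_\R$, set
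\[
\sP=\mathcal U/\mathcal U\mathfrak k,\qquad \sP_F=F\otimes\sP\simeq\mathcal U\otimes_{\mathcal U(\mathfrak k)}F .
\]
The module $\sP_F$ is projective and represents $\Hom_{K_\R}(F,\cdot)$. We have $\End(\sP)=Z$. Fix a $K_\R$-invariant inner product on each $F$. The anti-involution $g\mapsto g^{-1}$ then induces a duality $*$ on these projectives with $\sP_F^*=\sP_F$. It is $Z$-linear because $-1\in W$. Define a symmetric $Z$-valued form on $\Hom(\sP,\sP_F)$ by
\[
B_F(a,a')=a^*a' .
\]
At a real point $z$ of $\Spec Z$, the nondegenerate quotient of $B_F(z)$ is the invariant form on $\Hom_{K_\R}(F,\irr_\R(z))$. Every $K_\R$-type occurs in some $F$. Hence
\begin{equation}\label{e:unitary}
\irr_\R(z)\text{ is unitary}\iff B_F(z)\ge0\text{ for all }F .
\end{equation}

If $\mu\in\lam+2\Lambda$, then $G(\mu)=G(\lam)$ and $K(\mu)=K(\lam)$. Let $\caI$ be the intersection cohomology complex of a $P(\mu)$-orbit in $X(\lam)$, with stalks in even degrees. The convolution $\delta_\mu*\caI$ is a direct image from $K(\lam)\times^{K(\lam)\cap P(\mu)}X(\lam)$ to $X(\lam)$, and so it is semisimple. Let $\caG_\lam\subset D_{K(\lam)}(X(\lam))_0$ be the full subcategory of sums of summands of such convolutions. It is stable under duality.

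\begin{theorem}\label{t:model}
For every $F$ and $\lam$ there is a form on an object $\caF_\lam$ of $\caG_\lam$ with these properties.
\begin{enumerate}
\item The induced $\caO_\lam$-valued form on $\Hom(\delta_\lam,\caF_\lam)$ is isometric to $B_F\otimes_Z\caO_\lam$.
\item The forms $\Phi^F_\lam=\Pi(\caF_\lam)$ make up a system.
\end{enumerate}
\end{theorem}

We describe both sides by the same $\caO_\lam$-modules, and then match the forms.

\subsection{Whittaker functionals.}
Let $\mathrm{IC}_F$ be the Satake sheaf on the affine Grassmannian of $G$. Let $\kappa(F)$ be its $G[[t]]\rtimes\C^\times$-equivariant cohomology, with the parameter of $\C^\times$ set equal to $1$. It is a $Z$-bimodule, free of rank $\dim F$ on each side. By \cite[Theorem 6]{BF}, its complexification is the Kostant--Whittaker reduction of $F\otimes\mathcal U$.

Let $\mathcal K$ be the field of meromorphic germs on $\frh$ at $\lam$. Then $\mathcal K\otimes_Z\kappa(F)$ is a sum of eigenspaces for the right action, indexed by the weights $\omega\in\Lambda$ of $F$. On the eigenspace indexed by $\omega$, an element $a\in Z$ acts by the function $x\mapsto a(x+\omega)$. We call $\omega\bmod2\Lambda$ the \emph{label} of this eigenspace.

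Let $\caP_\lam$ be the category of summands of the $\sP_F$, after the morphisms are tensored with $\caO_\lam$. Recall that a Harish-Chandra module is \emph{large} if it has maximal Gelfand--Kirillov dimension. Let $\sQ\in\caP_\lam$ be the sum of the projective covers of the large irreducible modules with infinitesimal character $\lam$, and set $\Wh=\Hom(\sQ,\cdot)$.

\begin{lemma}\label{l:wh}
There are bimodule isomorphisms $\Wh(\sP_F)\simeq\caO_\lam\otimes_Z\kappa(F)$. The map
\[
\Hom(\sP_F,\sP_{F'})\longrightarrow\Hom_{\caO_\lam}(\Wh\sP_F,\Wh\sP_{F'})
\]
is split injective. Its image consists of the maps which preserve labels.
\end{lemma}

\begin{proof}
Send a module of finite length to the dual of the space of continuous Whittaker functionals on its smooth globalization. This functor is exact \cite{CHM}. It has dimension one on every principal series. Since $G_\R$ is adjoint, it is nonzero precisely on large modules (\cite{Ko}, \cite{V1}). It has a real structure, because an element of order two in the split torus inverts the Whittaker character. So this functor is $\Wh$.

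By Kostant's equivalence \cite{Ko}, tensoring a module with $F$ has the effect of tensoring its Whittaker space with $\kappa(F)$. The module $\sP$ is free over $Z$ \cite{KR}, and its fibers have the composition factors of spherical principal series. Hence $\Wh(\sP/\mathfrak a\sP)\simeq Z/\mathfrak a$ for each ideal $\mathfrak a$ of finite codimension. This gives the first assertion after completion and complexification. Isomorphism of finitely generated modules over a finite $\caO_\lam$-algebra descends along both operations.

Let $\mathfrak m\subset Z$ be the maximal ideal of $\lam$. The associated graded module of $\sP_{F'}/\mathfrak m\sP_{F'}$ is free over the functions on the nilpotent cone of the symmetric space. This cone is a complete intersection \cite{KR}. Thus
\begin{equation}\label{e:socle}
\text{every nonzero submodule of $\sP_{F'}/\mathfrak m\sP_{F'}$ is large.}
\end{equation}
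By exactness, the map in the lemma is injective modulo $\mathfrak m$. Both sides are free, so it is split injective.

For generic $x\in\frh_\C$, the principal series with continuous parameter $x$ are irreducible and pairwise inequivalent. They are indexed by $c\in\Lambda/2\Lambda$. The fiber of $\sP_F$ at $x$ is a sum of them, in which the weight $\omega$ contributes the one with $c=\omega\bmod2\Lambda$. So every morphism preserves labels, and $\Hom(\sP_F,\sP_{F'})$ has the same rank as the module of label-preserving maps. Being a direct summand, it is all of that module.
\end{proof}

\subsection{Cohomology.}
Write $\Gamma(\caF)$ for the morphisms in $D_{K(\lam)}(X(\lam))_0$ from the constant sheaf to $\caF$. It is a module over the local ring $C=H^*_{K(\lam)}(X(\lam))\otimes\caO_\lam$. Let $W(\lam)$ and $W_K$ be the Weyl groups of $G(\lam)$ and $K(\lam)$. They are the stabilizers of $\lam$ modulo $\Lambda$ and modulo $2\Lambda$. The ring $C\otimes\mathcal K$ is a product of copies of $\mathcal K$ indexed by $W_K\backslash W(\lam)$. Give the factor $W_Kw$ the label $w^{-1}\lam-\lam\bmod2\Lambda$. These labels are distinct. So an $\caO_\lam$-linear map between $\caO_\lam$-free $C$-modules is $C$-linear if and only if it preserves labels.

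\begin{lemma}\label{l:ff}
The functor $\Gamma$ from $\caG_\lam$ to $C$-modules is fully faithful.
\end{lemma}

\begin{proof}
We use Ginzburg's purity argument \cite{Gi}. Abbreviate $K=K(\lam)$. Let $\caF$ be a semisimple $K$-equivariant complex on $X(\mu)$. Its equivariant cohomology is free over $H^*_K(\mathrm{pt})$. The open cell contracts to the base point, so the stalk of $\mathbb D\caF$ there is pure and equals the cohomology of the cell. Cohomology of degree $k+1$ with supports in the complement of the cell has weights at least $k+1$. So global cohomology surjects onto the stalk, and the same holds $L(\mu)$-equivariantly. On the stalk, $H^*_{L(\mu)}(\mathrm{pt})$ acts through $H^*_{G(\mu)}(X(\mu))$. Therefore $K$-equivariant cohomology already surjects onto the $L(\mu)$-equivariant stalk, which is free over $H^*_K(\mathrm{pt})$.

Dualizing over $H^*_K(\mathrm{pt})$, we find that $\Hom(\delta_\mu,\caF)\to\Gamma(\caF)$ is split injective. By the localization theorem, its image is generically the part of $\Gamma(\caF)$ supported on the component of $\Spec H_K^*(X(\mu))$ defined by $\Gamma(\delta_\mu)$. Hence the image is the module of all $H_K^*(X(\mu))$-linear maps $\Gamma(\delta_\mu)\to\Gamma(\caF)$.

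Now $\Gamma$ turns convolution with $\caI$ into the tensor product with the bimodule $H^*_{P(\mu)}(\caI)$. It turns the adjoint convolution, with the dual kernel $\caI^\vee$, into the adjoint functor. Since $\Hom(\delta_\mu*\caI,\caF)=\Hom(\delta_\mu,\caF*\caI^\vee)$, the lemma follows from the case just treated.
\end{proof}

Let $\caP^0_\lam$ consist of the objects of $\caP_\lam$ all of whose labels occur in $C$.

\begin{lemma}\label{l:psi}
The category $\caP^0_\lam$ is a direct factor of $\caP_\lam$. There is a fully faithful functor $\Psi:\caP^0_\lam\to\caG_\lam$ with $\Gamma\circ\Psi=\Wh$. It takes $\sP$ to $\delta_\lam$, and takes the component $\sQ^0$ of $\sQ$ to the constant sheaf.
\end{lemma}

\begin{proof}
The action of $Z=\End(\sP)$ on the second factor decomposes $\sP_F=F\otimes\sP$ in $\caP_\lam$. The summands $\sP_{F,\mu}$ are indexed by the $W$-conjugacy classes of elements $\mu\in\lam+\Lambda$. The labels of $\sP_{F,\mu}$ have the form $w^{-1}\mu-\lam$ with $w\in W(\lam)$. If the class meets $\lam+2\Lambda$, they all occur in $C$. Otherwise none does. This proves the first assertion.

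Take $\mu\in\lam+2\Lambda$. The fixed locus of $(\mu,1)$ on the affine Grassmannian is a union of partial flag varieties of $G(\lam)$. The one through $t^{\lam-\mu}$ is $X(\lam)$, and the centralizer of $(\mu,1)$ in $G[[t]]$ is $P(\mu)$. The hyperbolic localization $\caI_\mu$ of $\mathrm{IC}_F$ to this component is $P(\mu)$-equivariant and semisimple, with even cohomology. Lemma \ref{l:wh} and the localization theorem give
\[
\Wh(\sP_{F,\mu})\simeq H^*_{P(\mu)}(X(\lam),\caI_\mu)\otimes\caO_\lam=\Gamma(\delta_\mu*\caI_\mu).
\]
The eigenspace of weight $w^{-1}\mu-\lam$ lies over the factor $W_Kw$ of $C\otimes\mathcal K$, so the labels agree. Lemmas \ref{l:wh} and \ref{l:ff} now define a fully faithful $\Psi$, with $\Psi(\sP)=\delta_\lam$.

Choose $\mu$ regular and in a chamber opposite to one containing $\lam$. Let $F$ be irreducible with extremal weight $\lam-\mu$. The $P(\mu)$-orbit of $t^{\lam-\mu}$ is then open in $X(\lam)$, and $\caI_\mu$ is nonzero on it. So the constant sheaf is a summand of $\caI_\mu$, and hence of $\delta_\mu*\caI_\mu$. Its preimage under $\Psi$ represents $\Wh$ on $\caP^0_\lam$, and therefore it is $\sQ^0$.
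\end{proof}

\subsection{Proof of Theorem \ref{t:model}.}
Let $\caF_\lam$ be the image under $\Psi$ of the component $\sP_F^0$ of $\sP_F$. Since $-1\in W$, each generic principal series is its own contragredient. So $*$ preserves labels. Contragredients of large modules are large, so there is an isomorphism $j:\sQ^0\to(\sQ^0)^*$. The induced involution of $\End(\sQ^0)=C$ preserves labels, and hence is trivial. Thus $j^*=\pm j$. The sign is $+$, because $a^*a$ is symmetric and nonzero for every nonzero $a:\sQ^0\to\sP$.

The formula $(a,a')\mapsto j^{-1}a^*a'$ therefore defines symmetric $C$-valued pairings on $\Wh(\sP_F^0)$ and $\Wh(\sP)$. They are perfect by Lemma \ref{l:wh}. By Lemma \ref{l:ff} we have $\Gamma(\mathbb D\caF)=\Hom_C(\Gamma\caF,C)$. So forms on an object $\caF$ of $\caG_\lam$ are the same as perfect symmetric $C$-valued pairings on $\Gamma(\caF)$. We obtain forms on $\caF_\lam$ and $\delta_\lam$.

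Multiply $j$ by a unit so that the form on $\delta_\lam$ is the standard one. The remaining freedom in $j$ is a unit of $C$ which equals $1$ on the factor with label $0$. Such a unit is a square, as $C$ is henselian local. So the isometry class of $\caF_\lam$ is well defined. Two maps $a,a':\sP\to\sP_F$ pull back the pairing on $\Wh(\sP_F^0)$ to $a^*a'$ times the pairing on $\Wh(\sP)$. This proves (1).

For (2), compatibility with $W$ is clear. Take $\lam'=\lam+\eta$ near $\lam$. The component of the fixed locus of $\eta$ through the base point of $X(\lam)$ is $X(\lam')$. The fixed locus in $S(\lam)$ is $S(\lam')$. After extending scalars to $\caO_{\lam'}$, the ring $C$ has a local factor $C'$ containing the label $0$. This is the ring attached to $X(\lam')$, with the same labels. Let $\sQ'\in\caP^0_{\lam'}$ be the corresponding summand of $\sQ^0$. It is indecomposable, since its endomorphism ring is $C'$.

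We claim that $\sQ'$ is the object $\sQ^0$ attached to $\lam'$. Lowest $K$-types are bounded near $\lam$. So we can choose $F_0$ such that every irreducible module with infinitesimal character near $\lam$ is a quotient of $\sP_{F_0}$. The split injection of Lemma \ref{l:wh} for $\Hom(\sP_{F_0},\sP)$ remains split at $\lam'$. Hence $\sQ'$ maps onto each irreducible submodule of the fiber of $\sP$ at $\lam'$. Such a submodule is large by \eqref{e:socle}, and the claim follows.

Specialize $\caF_\lam$ to $X(\lam')$. The result lies in $\caG_{\lam'}$. Indeed, the fixed components of the support of $\delta_\mu$ are the supports of the $\delta_{w\mu+\eta}$ with $w\in W_K$, and specialization commutes with the direct image defining convolution. By the claim, this specialization and $\caF_{\lam'}$ both have cohomology $\Hom(\sQ',\sP_F)$. Their pairings agree up to a unit of $C'$, and the same unit relates the two forms on $\delta_{\lam'}$. After normalizing the form on $\delta_{\lam'}$, the two objects are therefore isometric by Lemma \ref{l:ff}.

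Finally, passage to $S(\lam)$ commutes with specialization of forms up to an Euler class. This factor is the same for $\caF_\lam$ and $\delta_\lam$. It cancels against the normalization, because the standard skyscraper on $S(\lam)$ specializes to the standard skyscraper on $S(\lam')$. Since $p_!$ commutes with specialization, (2) follows. \qed

\section{Images of unitary modules}\label{s:unit}

\subsection{Linearity.}
The main result of this section holds for any system.

\begin{theorem}\label{t:linear}
Let $\Phi$ be a system. There is an additive map $N_\Phi:R(W)\to\mathbb Z$ such that
\[
n_\gam(\Phi)=N_\Phi\bigl(\irr(\gam)|_W\bigr)
\]
whenever $\gam$ is moderate and $\irr(\gam)$ is unitary.
\end{theorem}

\begin{proof}
Consider the finite family of systems consisting of $\Phi$ and the $\Sigma^\sigma$. We claim that for each moderate $\gam=(h/2+\nu,f,\phi)$ there are integers $a_\tau,a'_\tau$, indexed by the conjugacy classes of basic parameters, such that
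\begin{equation}\label{e:expand}
d_\gam=\sum_\tau a_\tau d_\tau,\qquad s_\gam=\sum_\tau a'_\tau s_\tau
\end{equation}
on every member of the family.

We use descending induction on $\dim Gf$. Put $\lam_t=h/2+t\nu$. By (H2) and \eqref{e:eig}, $\gam_t=(\lam_t,f,\phi)$ is a moderate parameter for $0<t\le1$. Fix $u\in[0,1]$. Decompose the forms of the family at $\lam_u$ orthogonally, and specialize them to $\lam_t$ for $t>0$ near $u$.

By (H4), summands other than the $I_{\gam'}$ receive no morphisms from $\Sigma_{\lam_u}$. Specialization is fully faithful, so they contribute no copy of $I_{\gam_t}$. A summand $(I_{\gam'},b_{\gam'})$ contributes a multiplicity and a signature which do not depend on the system. Negating $b_{\gam'}$ negates the signature. Both numbers vanish unless $f$ lies in the closure of the orbit of $\gam'$.

For $u=0$ the orbit of $f$ is open, so only basic $\gam'$ contribute. This gives \eqref{e:expand} for small $t$.

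Suppose $u>0$. If $\gam'$ has the orbit of $f$, the Fourier transform of $I_{\gam'}$ is a local system on that orbit near $f$. The component group of the stabilizer of $f$ is the same at $u$ and at $t$. So the specialization contains $I_{\gam_t}$ once if $\gam'=\gam_u$, and otherwise not at all. Hence
\[
d_{\gam_t}=d_{\gam_u}+\sum m_{\gam'}d_{\gam'},\qquad s_{\gam_t}=\pm s_{\gam_u}+\sum m'_{\gam'}s_{\gam'},
\]
where $\gam'$ runs over the moderate parameters at $\lam_u$ whose orbit has $f$ in its boundary. Each $L(\lam_u)$-orbit in $Gf\cap\frg_{-1}(\lam_u)$ is open and closed there. So these $\gam'$ belong to larger $G$-orbits, and the inductive hypothesis applies to them. Thus the set of $t\in(0,1]$ for which \eqref{e:expand} holds is open, closed and nonempty. The claim follows.

Now let $\irr(\gam)$ be unitary. Evaluating the first identity on the $\Sigma^\sigma$ gives $\irr(\gam)|_W=\sum a_\tau\irr(\tau)|_W$. On these systems $s_\gam=d_\gam$ and $s_\tau=d_\tau$, by unitarity. The linear independence in (H1) then forces $a'_\tau=a_\tau$. Subtracting the two identities for $\Phi$ gives $n_\gam(\Phi)=\sum a_\tau n_\tau(\Phi)$. So we may define $N_\Phi$ by $N_\Phi(\irr(\tau)|_W)=n_\tau(\Phi)$.
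\end{proof}

Write $N_F$ for the map attached to $\Phi^F$. We apply it to $\bbH$-modules through their $W$-characters. Since $n_\gam\ge0$, we have:
\begin{equation}\label{e:pos}
\parbox{0.8\textwidth}{If all constituents of a module are moderate and unitary, and $N_F$ vanishes on the module, then $N_F$ vanishes on each constituent.}
\end{equation}

The next lemma relates $N_F$ to the real group. It includes the case $M'=G$, $z=\lam$.

\begin{lemma}\label{l:near}
Let $M'$ be a Levi subgroup, and suppose $V=\irr_{\bbH_{M'}}(\lam)$ is unitary and all constituents of $\Ind V$ are moderate. Let $\eta\in\frh$ be generic in the center of the Lie algebra of $M'$. Put $z=\lam+i\epsilon\eta$, with $\epsilon>0$ small. Let $B_F^+$ be the induced form on $\Hom_{\caQ_\lam}(\delta_0,\Phi^F_\lam)$. Then $B_F^+$ can be evaluated at $z$, the form $B_F(z)$ is a pullback of $B_F^+(z)$, and $B_F^+(z)$ has exactly $N_F(\Ind V)$ negative squares.
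\end{lemma}

\begin{proof}
Since $V$ is Hermitian and $-1\in W$, the point $z$ of $\Spec Z$ is real. By (H4), $\End_{\caQ_\lam}(\delta_0)$ is a quotient of $\caO_\lam$. Evaluation at $z$ factors through this quotient as soon as $\eta$ fixes a point of $U_\lam$, for we may restrict to that point. In our applications the nilpotent element in the parameter of $V$ is visibly such a point. This holds in general, because its orbit is that of a constituent of $\Ind V$. Theorem \ref{t:model}(1) and the functoriality of $\Pi$ now show that $B_F(z)$ is a pullback of $B^+_F(z)$.

Let $B_\gam$ be the form on $\Hom(\delta_0,I_\gam)$ induced by $b_\gam$. By (H4), $B_F^+(z)$ is an orthogonal sum of forms $\pm B_\gam(z)$, with $n_\gam(\Phi^F)$ minus signs for each $\gam$.

To find $B_\gam(z)$, make the same construction with $\Sigma_\lam$. The module $\Hom(\delta_0,\Sigma_\lam)$ is generated by a spherical vector of norm one. So its nondegenerate quotient at $z$ is $\irr_\bbH(z)$. No root outside $M'$ is real on $z$. Hence $\irr_\bbH(z)=\Ind(V\otimes\C_{i\epsilon\eta})$, and this module is unitary. The rank of $B_\gam(z)$ is the rank on this module of the idempotent which defines $I_\gam$. That rank is constant as $\epsilon\to0$, so it equals the multiplicity $m_\gam$ of $\irr(\gam)$ in $\Ind V$.

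If $m_\gam\ne0$, then $\irr(\gam)$ is unitary. So $(I_\gam,b_\gam)$ is an orthogonal summand of $\Sigma_\lam$, and $B_\gam(z)\ge0$. The number of negative squares is therefore $\sum m_\gam n_\gam(\Phi^F)$. By Theorem \ref{t:linear} this is $N_F(\Ind V)$.
\end{proof}

\subsection{Vanishing of $N_F$.}
Let $f$ be distinguished in $M$, as in Section \ref{ssec:hecke}.

\begin{prop}\label{p:principal}
If $f$ is principal in $M$, then $N_F(E(f,0))=0$.
\end{prop}

\begin{proof}
Apply Lemma \ref{l:near} with $M'=M$ and $\lam=h/2$, so that $V$ is the trivial module. Here $\irr_\R(z)$ is a constituent of a representation induced from a unitary character. Hence $B_F(z)\ge0$. It is enough to show that the rank of $B_F^+(z)$ does not exceed that of $B_F(z)$.

Both forms are given by analytic matrices along the line $\lam+\C\eta$. Their ranks are constant on a punctured neighborhood of $\lam$. So we may compare them at the real point $\lam'=\lam+\epsilon\eta$. There the rank of $B_F$ is the multiplicity of $\delta_{\lam'}$ in $\caF_{\lam'}$. By Theorem \ref{t:model}(2), the rank of $B_F^+$ is the multiplicity of $\delta_0$ in $\Pi(\caF_{\lam'})$. We must show that no indecomposable object of $\caG_{\lam'}$ except $\delta_{\lam'}$ contributes a copy of $\delta_0$.

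We have $G(\lam')=M$. The variety $X(\lam')$ is the full flag variety of $M$, and $\frg_1(\lam')$ is the sum of its simple root spaces. Consider a summand of $\delta_\mu*\caI$.

If $\caI$ is supported at a point, the summand is the constant sheaf on a closed $K(\lam')$-orbit. A closed orbit which meets the open cell contains the base point, since the cell contracts to that point. So the summand is $\delta_{\lam'}$, or else $\Pi$ kills it.

Otherwise $\caI$ is supported on a Schubert variety of positive dimension. It is then pulled back along the $\mathbb P^1$-fibration attached to some simple root $\alpha$, and so is our summand. The image of the summand under $\Pi$ is invariant under translation by the root space of $\alpha$. Its Fourier transform is therefore supported on a hyperplane, while that of $\delta_0$ has full support.
\end{proof}

\begin{prop}\label{p:other}
Suppose $f$ is principal in every simple factor of $M$ but one, and has type $C_3(a_1)$, $D_n(a_1)$, $D_6(a_2)$ or $E_6(a_3)$ in that one. Then $N_F(E(f,0))=0$.
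\end{prop}

\begin{proof}
Normalize lengths so that long roots have squared length $2$. In the factor in question, $h/2$ is conjugate to $h_1/2+\nu_1$ as in the following table.
\[
\begin{array}{c|cccc}
f&(4,2)&(2n-3,3)&(7,5)&E_6(a_3)\\ \hline
f_1&(3,3)&(2n-3,1,1,1)&(6,6)&A_5\\
|\nu_1|^2&3/2&1&3/2&1/2
\end{array}
\]
Take $f_1=f$ in the other factors. Then $f_1$ is principal in a Levi subgroup. In the adjoint group of the factor, the centralizer of its triple is connected of type $A_1$. The positive root of this $A_1$ takes the value $1$ on $\nu_1$, and no number \eqref{e:eig} for $M$ reaches $1$ earlier along the ray. So the $\bbH_M$-modules $E_M(f_1,t\nu_1)$ are irreducible and Hermitian for $0\le t<1$. They are therefore unitary.

Inducing and letting $t\to1$, we see that all constituents of $E(f_1,\nu_1)$ are unitary. They are moderate by (H3), since every root is at most $\sqrt3$ on $\nu_1$. They include the constituents of $E(f,0)$. Finally $N_F(E(f_1,\nu_1))=N_F(E(f_1,0))=0$ by Proposition \ref{p:principal}. Now apply \eqref{e:pos}.
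\end{proof}

\subsection{Proof of Theorem \ref{t:main}.}\label{ssec:proof}
We drop the assumption that $-1\in W$. By \cite{B2} we may take $G$ to be exceptional. Suppose $\irr_\bbH(\lam)$ is unitary. Choose $f$ in the open orbit of $\frg_{-1}(\lam)$, and write $\lam=h/2+\nu$ with $\nu$ dominant for $\frz$.

We use one consequence of the $p$-adic classification (\cite[\S\S1.3, 3, 7]{BC}, and \cite{C1} for $G_2$ and $F_4$). Except for the orbit $4A_1$ in $E_8$, the element $\nu$ is the parameter of an irreducible unitary spherical principal series for the Hecke algebra of $\frz$. The lists of those parameters give:
\begin{equation}\label{e:bc}
\parbox{0.8\textwidth}{$-\nu$ is conjugate to $\nu$ under the Weyl group of $\frz$. The highest root of each simple factor of $\frz$ is less than $2$ on $\nu$, and is less than $1$ if the factor has type $A$ or $C$.}
\end{equation}
For $4A_1$ in $E_8$, the algebra $\frz$ has type $C_4$ and the complementary series is larger. In coordinates in which the long roots are $2\nu_i$, it lies in the set $0\le\nu_1\le\dots\le\nu_4<1$.

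\begin{lemma}\label{l:bound}
We have $f\in U_\lam$. If $G$ has type $E_6$, this remains true inside $E_7$.
\end{lemma}

\begin{proof}
By \eqref{e:bc}, the component of $\nu$ in a simple factor of $\frz$ lies in the fundamental alcove or in its double. Evaluating at the vertices gives $|\nu|^2<\sum m_ir_i$ when $\nu\neq0$. Here $m_i$ is the Dynkin index in $\frg$ of the $i$th factor, and $r_i$ is given by the table below. (For $E_6$ we use that $-\nu$ is conjugate to $\nu$.)
\[
\begin{array}{c|ccccc}
\text{type}&A_n,\,C_n&G_2&B_3,B_4,D_4,F_4,E_6,E_8&B_5&B_6,D_6,E_7\\ \hline
r&n/2&8/3&4&5&6
\end{array}
\]
The algebras $\frz$ and their embeddings are listed in \cite{LT}. We write indices greater than one as superscripts.

In $G_2$, $F_4$ and $E_6$ the sum is at most $9/2$, a value attained by $A_1^8A_1$ in $F_4$. So $|\nu|^2<9/2$, and every root is less than $3$ on $\nu$. For $E_6$ this applies to the roots of $E_7$ as well. The lemma follows for these groups from \eqref{e:eig}.

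In $E_7$ and $E_8$ the sum is at most $6$ if all indices equal one. The other semisimple types which occur are
\[
B_3A_1^6,\quad G_2^2A_1,\quad G_2^2,\quad G_2A_1^3,\quad C_2A_1^2,\quad C_2^2,\quad C_2^3,\quad A_2^2,\quad A_2^6,
\]
and products of factors $A_1$. In these products the indices add up to at most $16$, except for the orbit $A_3+A_2+A_1$. Leaving that orbit aside, we get $|\nu|^2<8$. This also holds for $4A_1$ in $E_8$, where $|\nu|^2=2\sum\nu_i^2$.

Consider \eqref{e:eig}. If $j=0$, then $\beta$ is zero or a root of $\frz$, and $\beta(\nu)<2$. If $j\ge1$, then $\beta$ is the projection to the center of the Lie algebra of $M$ of a root which is not orthogonal to all roots of $M$. Hence $|\beta|^2\le3/2$, and
\[
\beta(\nu)-j/2<\sqrt{12}-1/2<3 .
\]

For $A_3+A_2+A_1$, the algebra $\frz$ has type $A_1^{24}$ in $E_7$ and $A_1^{24}A_1$ in $E_8$. Thus $\nu=s\varpi+s'\alpha^\vee$ with $0\le s<1$ and $0\le s'<1/2$. Here $\varpi$ is the fundamental coweight of $E_7$ at the branch node, and $\alpha$ is a root of $E_8$ orthogonal to $E_7$. On $E_7$ the integers $j$ are even, and $\beta(\nu)<4$. On the two $56$-dimensional summands of $E_8$ we have $\beta(\nu)<3+1/2$. So \eqref{e:eig} is less than $3$ for $j\ge1$ here too.
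\end{proof}

If $\nu=0$, then $\irr_\R(\lam)$ is unitary by \cite[Corollary 1.3]{Mi}, which asserts this for every nilpotent orbit. So suppose $\nu\ne0$. By \eqref{e:bc}, $\frz$ is not abelian. The Bala--Carter list then leaves three possibilities:
\begin{enumerate}
\item[(a)] $f$ is covered by Proposition \ref{p:principal} or Proposition \ref{p:other};
\item[(b)] $G$ has type $E_8$ and $f$ has type $E_6(a_1)$;
\item[(c)] $G$ has type $E_8$ and $f$ has type $E_7(a_k)$ with $1\le k\le5$.
\end{enumerate}

\emph{Case} (a), \emph{$G$ not of type $E_6$.} Here $-1\in W$. The two propositions and \eqref{e:pos} show that $N_F$ vanishes on every constituent of $E(f,0)$. By (H3), $N_F(\irr_\bbH(\lam))=0$. The parameter of $\irr_\bbH(\lam)$ is moderate by Lemma \ref{l:bound}. Lemma \ref{l:near} with $M'=G$ now gives $B_F(\lam)\ge0$ for all $F$. By \eqref{e:unitary}, $\irr_\R(\lam)$ is unitary.

\emph{Case} (a), \emph{$G$ of type $E_6$.} Regard $E_6$ as the type of a Levi subgroup $M'$ of $E_7$, and let $V=\irr_{\bbH_{M'}}(\lam)$. The constituents of $\Ind V$ are among those of $E(f,\nu)$. They are moderate by (H3) and Lemma \ref{l:bound}. The $W$-character of $\Ind V$ is a sum of $W$-characters of constituents of $E(f,0)$. As before, $N_F(\Ind V)=0$. By Lemma \ref{l:near}, $B_F(\lam+i\epsilon\eta)\ge0$ for small $\epsilon>0$.

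The spherical representation of the real group of type $E_7$ with this parameter is irreducibly induced from $\irr_\R(\lam)\otimes\C_{i\epsilon\eta}$, and it carries the induced form. Its signature on each $K$-type is independent of $\epsilon$. It is therefore unitary, and so is $\irr_\R(\lam)$ by \cite[Theorem 16.10]{Kn}.

\emph{Case} (b). Here $\frz$ is the subalgebra $A_2$ orthogonal to $E_6$. By \eqref{e:bc}, $\nu=s\alpha^\vee$ for a root $\alpha$ of $\frz$, with $0\le s<1/2$. So $\lam$ lies in the derived algebra of a Levi subalgebra of type $E_6+A_1$. It is unitary for the first factor by \cite{Mi}, and it lies in the complementary series of the second. Unitary induction finishes this case.

\emph{Case} (c). Let $\alpha$ be the highest root, which is orthogonal to the standard $E_7$, and take $h$ dominant for $E_7$. By \eqref{e:bc}, $\lam$ is one of the points $\lam_s=h/2+s\alpha^\vee$ with $0\le s<1/2$. The weighted Dynkin diagrams show that $h/2$ is not in the coroot lattice of $E_7$. So on $\lam_s$ a positive root outside $E_7$ takes the value $2s$ or a value in $s+\frac12+\mathbb Z$. None of these is an odd integer.

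The normalized long intertwining operator of the spherical principal series is a product of rank one factors. The factors for the roots outside $E_7$ are thus regular and invertible. The others make up the long operator of $E_7$, which does not depend on $s$. Moreover the spherical vector is cyclic, because no positive root takes a negative odd value. So on each $K$-type the form defining $\irr_\R(\lam_s)$ is continuous and of constant rank for $0\le s<1/2$. It is positive semidefinite at $s=0$ by \cite{Mi}, and hence for all such $s$. \qed

\end{document}
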